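\documentclass[a4paper,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}
\usepackage[T1]{fontenc}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{question}{Question}
\numberwithin{equation}{section}

\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\inter}{int}
\DeclareMathOperator*{\esssup}{ess\,sup}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\Hn}{\mathbb H^n}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cC}{\mathcal C}
\newcommand{\br}{\overline}

\begin{document}

\title[Removable sets of positive measure]{On the removability of sets of positive measure for quasiconformal mappings of the Heisenberg group}
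\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In each Heisenberg group $\Hn$ we construct open sets $U$ of arbitrarily small measure such that, for every $K\geq 1$, a homeomorphism that is $K$-quasiconformal on $U$ is $K$-quasiconformal everywhere. In particular, $\Hn$ contains quasiconformally removable Cantor sets of positive measure. This answers in the negative the Heisenberg case of the question whether removable sets must be null. It also shows that not even the modulus of the Beltrami coefficient can be prescribed.
\end{abstract}

\maketitle

\section{Introduction}

This paper solves the problem of \emph{removability of sets of positive measure} for quasiconformal mappings of the Heisenberg groups. A closed set $E$ is \emph{removable} if every homeomorphism of the ambient space that is quasiconformal off $E$ is quasiconformal everywhere. The problem asks whether such a set must have measure zero. We prove that in $\Hn$ the answer is negative for every $n\geq1$. Our sets are removable locally, and with no loss in the dilatation. The proof relies on the contact structure and gives no information about Euclidean space.

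In the plane the answer is affirmative, because the measurable Riemann mapping theorem allows one to place dilatation on any set of positive area; see Kaufman and Wu \cite{KW} for a refinement. Elsewhere, the problem tests how much of this existence theory survives. For $\R^n$, $n\geq3$, it was recorded as open by Ntalampekos and Wu \cite{NW}. We do not know of a separate statement for $\Hn$ in print, but the same existence theorem has been missing there since the work of Kor\'anyi and Reimann \cite{KR85,KR95}; see the survey \cite{Pla}. Quasiconformal mappings of $\Hn$ are nevertheless plentiful. They include all compactly supported contact diffeomorphisms, they can distort Hausdorff dimension almost arbitrarily \cite{Bal}, and a large class of weights are comparable to their Jacobians \cite{Aus}.

We now give the definitions. Let $I$ be the standard complex structure on $\R^{2n}$ and let $\omega(\xi,\zeta)=I\xi\cdot\zeta$. The group $\Hn$ is $\R^{2n}\times\R$ with the product
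\[
(z,t)(z',t')=\bigl(z+z',\,t+t'+\tfrac12\omega(z,z')\bigr).
\]
It carries the left-invariant metric $d(x,y)=\|x^{-1}y\|$, where $\|(z,t)\|=(|z|^4+16t^2)^{1/4}$, and the dilations $\delta_r(z,t)=(rz,r^2t)$. The Lebesgue measure $|B(x,r)|$ of a ball is proportional to $r^Q$, where $Q=2n+2$. The vector fields $T=\partial_t$ and $X_\xi=\partial_\xi+\frac12\omega(z,\xi)T$, $\xi\in\R^{2n}$, satisfy $[X_\xi,X_\zeta]=\omega(\xi,\zeta)T$. The horizontal derivative $Du$ of a function $u$ is given by $(Du)\xi=X_\xi u$.

An \emph{embedding} is a continuous injective map $f=(F,h)$ from an open subset of $\Hn$ into $\Hn=\R^{2n}\times\R$. It is \emph{quasiconformal} if the function
\[
H_f(x)=\limsup_{r\to0}\frac{\max\{d(f(x),f(y)):d(x,y)\leq r\}}{\min\{d(f(x),f(y)):d(x,y)=r\}}
\]
is bounded, and \emph{locally quasiconformal} if $H_f$ is locally bounded. In either case $F$ and $h$ have weak horizontal derivatives in $L^Q_{\mathrm{loc}}$, and almost everywhere
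\begin{equation}\label{eq:contact}
X_\xi h=\tfrac12\omega(F,X_\xi F)\qquad\text{and}\qquad DF\in\cC.
\end{equation}
Here $\cC$ is the set of real $2n\times2n$ matrices $A$ such that $A^{\mathsf T}IA=\rho(A)I$ for some real number $\rho(A)$. For $A\in\cC$ we put $J(A)=|\rho(A)|^{n+1}$. A locally quasiconformal embedding is \emph{$K$-quasiconformal} if
\[
\|DF\|^Q\leq KJ(DF)\quad\text{a.e.,}
\]
where $\|\cdot\|$ is the operator norm. An embedding is quasiconformal if and only if it is $K$-quasiconformal for some $K$. For these facts see \cite{Pan,KR95,HKST}.

Our main result has the following two forms.

\begin{thm}\label{thm:main1}
Let $n\geq1$ and $\varepsilon>0$. There is an open set $U\subset\Hn$ with $|U|<\varepsilon$ that has the following property. If $\Omega\subset\Hn$ is open, $K\geq1$, and $f\colon\Omega\to\Hn$ is an embedding that is $K$-quasiconformal on $\Omega\cap U$, then $f$ is $K$-quasiconformal on $\Omega$.
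\end{thm}

\begin{thm}\label{thm:main2}
Let $Z\subset\Hn$ be a measurable set with $0<|Z|<\infty$, and let $\varepsilon>0$. Then $Z$ contains a removable Cantor set $E$ with $|Z\setminus E|<\varepsilon$.
\end{thm}

Nothing is assumed about $f$ outside $U$ beyond continuity and injectivity, and a single set $U$ serves for all $K$. The case $K=1$ of Theorem \ref{thm:main1} follows from the Liouville theorem \cite{KR85,Cap}, with any connected dense open set as $U$. For $K>1$ there is no such local rigidity. In this respect $\Hn$ differs from the quaternionic Heisenberg groups, all of whose quasiconformal mappings are conformal \cite{Pan}. It is natural to ask what happens in between.

\begin{question}
Does every non-abelian Carnot group contain a removable compact set of positive measure?
\end{question}

The earlier removability theorems known to us in this setting concern null sets. Balogh and Koskela \cite{BK} proved that spherically porous sets are removable in Loewner spaces. The work of Balogh, Koskela and Rogovin \cite{BKR} covers sets of $\sigma$-finite Hausdorff $(Q-1)$-measure; see Esmayli, Koskela and Nguyen \cite{EKN} for the sharpness of results of that type in metric spaces.

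Theorem \ref{thm:main1} has content even for mappings that are already known to be quasiconformal. Write $K_f=\|DF\|^Q/J(DF)$ for the pointwise dilatation.

\begin{cor}\label{cor:dilatation}
Let $U$ be as in Theorem \ref{thm:main1}. Every quasiconformal embedding $f\colon\Omega\to\Hn$ satisfies $\esssup_{\Omega}K_f=\esssup_{\Omega\cap U}K_f$.
\end{cor}

For instance, let $E\subset\mathbb H^1\setminus U$ be compact and of positive measure, and let $0\leq k_1<k_2<1$. Then no quasiconformal mapping has a Beltrami coefficient of modulus $k_2$ on $E$ and at most $k_1$ off $E$, however the argument of the coefficient is chosen.

\subsection{Overview of the construction}

The main work is in Section \ref{sec:perforated}. We remove from $\Hn$ a periodic family of unit balls, called \emph{beads}, which are strung along vertical lines lying far apart. A mapping with a given dilatation bound off the beads resembles, at large scales, a quasiconformal mapping with a slightly worse bound. Proposition \ref{prop:perforated} states that the loss is an arbitrarily small multiple of the proportion of volume occupied by the beads.

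Here is a heuristic explanation. Consider a mapping that is close to the identity far from one column of beads. To first order it is given by a contact vector field, and the average of such a field in the variable $t$ is a Hamiltonian field on $\R^{2n}$. The linearized dilatation bound is a second order differential inequality for the Hamiltonian. To profit from the column, the Hamiltonian must behave at infinity like a fundamental solution of the corresponding operator, while its Hessian must be square integrable. These demands are incompatible, because the symbol of the operator is indefinite. In the plane the perturbation is an arbitrary vector field, and no such obstruction arises.

In Section \ref{sec:scheme} we superimpose many perforations at widely separated scales. The remaining volume then becomes small while the accumulated loss is still small. The same bookkeeping, with length in place of dilatation, appears in the carpets of Bishop \cite{Bis} and Kovalev \cite{Kov}. The theorems are deduced in Section \ref{sec:removability}.

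We use the following standard facts. For an embedding $f$, let $\mu_f(Z)=|f(Z)|$. Modulus always means $Q$-modulus. Given $s\geq0$, we call a Borel function $g\geq0$ an \emph{upper gradient of $f$ at scale $s$} in an open set $V$ if $d(f(x),f(y))\leq\int_\gamma g$ for all rectifiable curves $\gamma$ in $V$ of length at least $s$, outside a family of modulus zero; here $x,y$ are the endpoints of $\gamma$.

\begin{thm}\label{thm:facts}
There is a constant $\Lambda=\Lambda(n)\geq2$ such that the following hold.
\begin{enumerate}[\upshape(i)]
\item \textup{(\cite{HK98})} If $Z,Z'\subset\br B(x,r)$ are disjoint continua of diameter at least $\tau r$, then the curves joining them in $B(x,\Lambda r)$ have modulus at least $c(n,\tau)>0$.
\item \textup{(\cite{Jer,HaK})} Let $q=2Q/(Q+2)<2$. If $B$ is a ball of radius $r$ and $u_B$ is the mean over $B$ of a function $u$ with $Du\in L^q(\Lambda B)$, then
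\[
\Bigl(\frac1{|B|}\int_B|u-u_B|^2\Bigr)^{1/2}\leq C(n)\,r\Bigl(\frac1{|B|}\int_{\Lambda B}|Du|^q\Bigr)^{1/q}.
\]
\item \textup{(\cite{Pan,KR95,HKST})} If $f$ is locally quasiconformal, then $\|DF\|$ is an upper gradient of $f$ at scale $0$, and $d\mu_f=J(DF)\,dx$.
\end{enumerate}
\end{thm}

We write $|A|$ for the Hilbert--Schmidt norm, $\xi\otimes\zeta$ for the matrix $\xi\zeta^{\mathsf T}$, and $\nu(\varphi)$ for the action of a measure or distribution $\nu$ on a function $\varphi$. A ball is \emph{rational} if its center and radius are rational. The letters $C,c$ denote positive constants that may change at each occurrence. Unless stated otherwise, they depend only on $n$ and on the norm $N$ introduced below.

\section{Quasiconformal mappings of perforated domains}\label{sec:perforated}

The operator norm is not strictly convex, so we approximate it. In this section and the next we fix a norm
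\begin{equation}\label{eq:N}
N(A)=\bigl(\alpha_1\|A\|^2+\alpha_2|A|^2\bigr)^{1/2},\qquad \alpha_1,\alpha_2>0,\quad \alpha_1+2n\alpha_2\leq1.
\end{equation}
For $\lambda\geq1$ let $\cC_\lambda=\{A\in\cC:N(A)^Q\leq\lambda^QJ(A)\}$. This closed cone contains the identity. An embedding is \emph{of class $\cQ(\lambda)$} on an open set if it is locally quasiconformal there and $DF\in\cC_\lambda$ a.e.

Given $S\geq100$, let $\Sigma=S\Z^{2n}\times100\Z$. The beads are the balls $B_y=\br B(y,1)$, $y\in\Sigma$, and $P$ is their union. Distinct points of $\Sigma$ are at distance at least $20$.

\begin{prop}\label{prop:perforated}
For every $\varepsilon>0$ there is $S\geq100$ with the following property. Let $1\leq\lambda\leq2$, let $\Omega$ be a domain, and let $r_j\to0$. Suppose that $f_j\colon\Omega\to\Hn$ are uniformly bounded embeddings and that $f_j$ is of class $\cQ(\lambda)$ on $\Omega\setminus\delta_{r_j}P$. Then
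\begin{enumerate}[\upshape(a)]
\item a subsequence converges locally uniformly to a map $f$;
\item $f$ is constant or an embedding of class $\cQ(\lambda(1+\varepsilon S^{-2n}))$ on $\Omega$;
\item if the $f_j$ are of class $\cQ(\lambda)$ on all of $\Omega$, then $f$ is constant or of class $\cQ(\lambda)$.
\end{enumerate}
\end{prop}

The rest of the section is devoted to the proof.

\subsection{Compactness}

We begin with three topological remarks.
\begin{enumerate}
\item[(T1)] If an embedding is defined near a closed ball $B$ and maps $\partial B$ into a closed ball $B'$, then it maps $B$ into $B'$. Indeed, the complement of $B'$ is connected and unbounded, and it misses the boundary of the image of $B$.
\item[(T2)] If embeddings $f_j$ converge locally uniformly to a map $f$ that is not constant on any nondegenerate continuum, then $f$ is injective. To see this, suppose that $f(x)=f(y)$ with $x\neq y$, and take a small closed ball $B$ centered at $x$ and missing $y$. An initial piece of the Euclidean segment from $f_j(x)$ to $f_j(y)$ pulls back to an arc in $B$ from $x$ to $\partial B$. The map $f$ is constant on any Hausdorff limit of these arcs.
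\item[(T3)] If embeddings $f_j$ converge locally uniformly to an embedding $f$, and $V$ is open, then each compact subset of $f(V)$ lies in $f_j(V)$ for large $j$, by degree theory. It follows by dominated convergence that $\mu_{f_j}(\varphi)\to\mu_f(\varphi)$ for continuous $\varphi$ with compact support.
\end{enumerate}

The next two lemmas follow the modulus method of Heinonen and Koskela \cite{HK95,HK98}.

\begin{lemm}\label{lem:osc}
Let $f$ be an embedding of $B(x,4r)$, and let $g$ be an upper gradient of $f$ at scale $s\leq r/(25\Lambda)$ in the annulus $V=B(x,4r)\setminus\br B(x,2r)$. Then $\diam f(B(x,3r))\leq C\|g\|_{L^Q(V)}$.
\end{lemm}

\begin{proof}
Put $a=\|g\|_{L^Q(V)}$ and $r_1=r/(25\Lambda)$. Fix $y\in\partial B(x,3r)$. After a left translation we have $f(y)=0$. Let $r'\in\{r_1,5r_1\}$, and let $u$ be a coordinate function of $f$. Pulling back rays parallel to the corresponding coordinate axis, we find two arcs from $\br B(y,r')$ to $\partial B(y,5r')$ such that $u\leq\min_{\br B(y,r')}u$ on the first and $u\geq\max_{\br B(y,r')}u$ on the second. They contain subarcs $Z\subset\br B(y,2r')$ and $Z'\subset\br B(y,5r')\setminus B(y,4r')$, respectively, of diameter at least $r'$. Every curve joining $Z$ to $Z'$ has length at least $s$, and $B(y,5\Lambda r')\subset V$. By Theorem \ref{thm:facts}(i) there are $b\in Z$ and $b'\in Z'$ with $d(f(b),f(b'))\leq Ca$. The oscillation of $u$ on $\br B(y,r')$ is at most $|u(b)-u(b')|$.

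Taking $r'=5r_1$ and the coordinates of $F$, we obtain $|F|\leq Ca$ on $\br B(y,5r_1)$. Taking $r'=r_1$ and $u=h$, we obtain $|h|\leq Ca^2$ on $\br B(y,r_1)$, because
\[
|h(b)-h(b')|\leq d(f(b),f(b'))^2+|F(b)|\,d(f(b),f(b')).
\]
Thus $\diam f(B(y,r_1))\leq Ca$. The sphere $\partial B(x,3r)$ is connected and is covered by boundedly many such balls. Now apply (T1).
\end{proof}

\begin{lemm}\label{lem:compact}
Let $f_j$ be embeddings of a domain $\Omega$ such that $|f_j(\Omega)|$ and $f_j(x_0)$ are bounded, for some $x_0\in\Omega$. Suppose that there are $C_0\geq1$ and $s_j\to0$ with
\[
\bigl(\diam f_j(B(x,s_j))\bigr)^Q\leq C_0\,\mu_{f_j}(B(x,C_0s_j))\quad\text{whenever }B(x,C_0s_j)\subset\Omega.
\]
Then a subsequence converges locally uniformly to a constant or to a quasiconformal embedding.
\end{lemm}

\begin{proof}
Constants in this proof may depend on $C_0$ and $\sup_j|f_j(\Omega)|$. Let $g_j(x)=4s_j^{-1}\diam f_j(B(x,s_j))$. Cutting a curve into arcs of length between $s_j/4$ and $s_j/2$, we see that $g_j$ is an upper gradient of $f_j$ at scale $s_j$ in any given relatively compact subdomain, once $j$ is large. By Fubini's theorem, the integral of $g_j^Q$ over a compact set is at most $C$ times the $\mu_{f_j}$-measure of its $C_0s_j$-neighborhood. Suppose that $\br B(x,r)\subset\Omega$. Applying Lemma \ref{lem:osc} to $k$ disjoint annuli gives $(\diam f_j(B(x,2^{-k}r)))^Q\leq C/k$ for large $j$. Hence the sequence is equicontinuous.

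Pass to a subsequence such that $f_j\to f$ locally uniformly, $g_j\to g$ weakly in $L^Q_{\mathrm{loc}}$, and $\mu_{f_j}\to\mu$ weakly. Then $g^Q\,dx\leq C\mu$, and the push-forward $f_*\mu$ is at most Lebesgue measure. By the lemmas of Mazur and Fuglede, $g$ is an upper gradient of $f$ at scale $0$. Let $y\in\Hn$ and $0<a<b$. The density that equals $g/(d(f,y)\log(b/a))$ on $\{a<d(f,y)<b\}$ and vanishes elsewhere shows that the curves in $\Omega$ joining $\{d(f,y)\leq a\}$ to $\{d(f,y)\geq b\}$ have modulus at most
\begin{equation}\label{eq:ring}
C(\log(b/a))^{1-Q}.
\end{equation}

Suppose that $f\equiv y$ on a nondegenerate continuum containing a point $x$, and that $B(x,\Lambda r)\subset\Omega$. If $f\neq y$ somewhere in $B(x,r)$, then $d(f,y)\geq b>0$ on a small closed ball in $B(x,r)$. Letting $a\to0$ in \eqref{eq:ring} contradicts Theorem \ref{thm:facts}(i). So $f\equiv y$ on $B(x,r)$. The same applies at every interior point of $f^{-1}(y)$. The interior of this set is therefore relatively closed, and $f$ is constant.

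If $f$ is not constant, it is thus an embedding, by (T2). Fix $x$ and a small $r$, and let $b$ and $a$ be the numerator and denominator in the definition of $H_f(x)$. The continuum $f^{-1}(\br B(f(x),a))$ lies in $\br B(x,r)$ and joins $x$ to $\partial B(x,r)$. Pulling back an orbit of the dilations centered at $f(x)$, we find an arc in $\br B(x,2r)$ from $\br B(x,r)$ to $\partial B(x,2r)$ on which $d(f,f(x))\geq b$. Theorem \ref{thm:facts}(i) and \eqref{eq:ring} now give $b/a\leq C$.
\end{proof}

Suppose that an embedding $f$ is locally quasiconformal off $P$, with $|DF|^Q\leq CJ(DF)$ there. Then
\begin{equation}\label{eq:round}
\bigl(\diam f(B(x,1/4))\bigr)^Q\leq C\mu_f(B(x,7))
\end{equation}
whenever $f$ is defined on $B(x,7)$. This follows from Lemma \ref{lem:osc}, applied to $B(y,4)$ if $d(x,y)\leq5/2$ for some $y\in\Sigma$, and to $B(x,1)$ otherwise. After rescaling, \eqref{eq:round} is the hypothesis of Lemma \ref{lem:compact}.

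\subsection{The defect of an embedding}\label{sec:defect}

We next express the condition $DF\in\cC_\lambda$ by inequalities that make sense for arbitrary embeddings. Let $1\leq\lambda\leq2$, and let $\ell$ be a linear functional on matrices with
\begin{equation}\label{eq:ell}
\max\{\ell(A):N(A)\leq\lambda\}=1.
\end{equation}
All estimates below are uniform in $\lambda$ and $\ell$. For $A\in\cC$ put
\[
\Gamma(A)=\frac{J(A)}Q+1-\frac1Q-\ell(A).
\]

\begin{lemm}\label{lem:convex}
We have $\Gamma\geq0$ on $\cC_\lambda$. There is $A_0\in\cC_\lambda$ with $J(A_0)=1$ and $\ell(IA_0)=0$ such that
\[
\Gamma(A)\geq c\bigl(\Gamma(A_0)+|A-A_0|^2+|A-A_0|^Q\bigr)\quad\text{for all }A\in\cC_\lambda.
\]
\end{lemm}

\begin{proof}
Write $N_\lambda=N/\lambda$, and let $A_1$ attain the maximum in \eqref{eq:ell}. The function $\frac12N_\lambda^2+\frac12-\ell$ is nonnegative and vanishes at $A_1$. It is strongly convex by \eqref{eq:N}, so it is at least $c|A-A_1|^2$. By Young's inequality, on $\cC_\lambda$ we have
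\[
\Gamma\geq\tfrac1QN_\lambda^Q+1-\tfrac1Q-\ell\geq\tfrac12N_\lambda^2+\tfrac12-\ell.
\]
Using the middle expression for large $A$, we obtain
\begin{equation}\label{eq:A1}
\Gamma(A)\geq c\bigl(|A-A_1|^2+|A-A_1|^Q\bigr),\qquad A\in\cC_\lambda.
\end{equation}

Let $A_0$ maximize $\ell$ on the compact set $\cC_\lambda\cap\{J=1\}$. This set is invariant under left multiplication by $\exp(\vartheta I)$, $\vartheta\in\R$. Hence $\ell(IA_0)=0$ and $0\leq\ell(A_0)\leq1$. For $A\in\cC_\lambda$ we have
\[
\ell(A)\leq\ell(A_0)J(A)^{1/Q}\leq\ell(A_0)\bigl(J(A)/Q+1-1/Q\bigr).
\]
Since $\Gamma(A_0)=1-\ell(A_0)$, this gives $\Gamma(A)\geq(1-1/Q)\Gamma(A_0)$. The lemma follows by applying \eqref{eq:A1} to both $A$ and $A_0$.
\end{proof}

Note that $A_0$ and $A_0^{-1}$ are bounded, since $N(A_0)\leq2$ and $|\det A_0|=1$. The \emph{defect} of an embedding $f=(F,h)$ is the distribution $G=G_f$ given by
\[
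G(\varphi)=\frac1Q\,\mu_f(\varphi)+\Bigl(1-\frac1Q\Bigr)\int\varphi+\int\ell(F\otimes D\varphi).
\]
It equals $\Gamma(DF)$ wherever $f$ is locally quasiconformal, and it is unchanged by left translations of the target. By (T3), it is continuous under locally uniform convergence of embeddings to an embedding.

Now let $f$ be of class $\cQ(\lambda)$ off the beads. We call the measure $e$ that has density $\Gamma(DF)$ off the beads and vanishes on them the \emph{energy} of $f$. It satisfies $0\leq e\leq C(\mu_f+dx)$. For each bead $B_y$ such that $B(y,4)$ is compactly contained in the domain of $f$, put
\[
e_y=e(B(y,4)),\qquad d_y=(1+e_y)^{1/Q}.
\]
Lemmas \ref{lem:convex} and \ref{lem:osc} give
\begin{equation}\label{eq:bead}
\|DF\|_{L^Q(B(y,4)\setminus B_y)}+\diam f(B(y,3))\leq Cd_y,\qquad \mu_f(B(y,3))\leq C(1+e_y).
\end{equation}
The distribution $G-e$ is supported on the beads. If $\varphi$ is supported in $B(y,2)$, then
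\begin{align*}
(G-e)(\varphi)={}&\frac1Q\int_{B_y}\varphi\,d\mu_f+\Bigl(1-\frac1Q\Bigr)\int_{B_y}\varphi\\
&+\int\ell\bigl((F-F(y))\otimes D\varphi\bigr)+\int_{B(y,2)\setminus B_y}\varphi\,\ell(DF).
\end{align*}
Fix a smooth function $0\leq\theta\leq1$ that is supported in $B(0,2)$ and equals $1$ near $\br B(0,1)$. Let $\theta_y(x)=\theta(y^{-1}x)$ and $b_y=(G-e)(\theta_y)$. We replace $G$ by the signed measure
\[
\nu(\varphi)=e(\varphi)+\sum_yb_y\varphi(y).
\]
The preceding formula and \eqref{eq:bead} yield
\begin{gather}
-Cd_y\leq b_y\leq C(1+e_y),\label{eq:b}\\
|G(\varphi)-\nu(\varphi)|\leq C\sum_y(1+e_y)\operatorname{Lip}(\varphi|_{B(y,2)}).\label{eq:Gnu}
\end{gather}
For the second inequality, apply the formula to $\theta_y(\varphi-\varphi(y))$.

By \eqref{eq:b}, a typical bead lowers the defect by at most a constant. We have to show that the energy around the beads makes up for nearly all of this amount.

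\subsection{Two lemmas from Fourier analysis}

The first lemma rests on the simplest case of H\"ormander's subelliptic estimate \cite{Hor}.

\begin{lemm}\label{lem:bilinear}
Let $W\in L^2(\Hn;\R^{2n})$ have compact support, with $DW\in L^2$. Define a $1$-form $\kappa$ on $\R^{2n}$ by $\kappa(\xi)=\int\omega(W,X_\xi W)\,dt$. Then $d\kappa$ is a measure of total variation at most $C\|DW\|_2^2$. Moreover, for every radial $u\in C_c^\infty(\R^{2n})$,
\[
\Bigl|\int\kappa(I\nabla u)\,dz\Bigr|\leq C\sup_z\bigl(|z||\nabla u(z)|\bigr)\,\|DW\|_2^2.
\]
\end{lemm}

\begin{proof}
By approximation we may assume that $W$ is smooth. Let $\widehat W(z,\tau)$ be its unitary Fourier transform in $t$, and let $|\xi|=1$. For fixed $\tau$, the fields $X_\xi$ and $X_{I\xi}$ become skew-symmetric operators on $L^2(\R^{2n})$ with commutator $\sqrt{-1}\,\tau$. Pairing the commutator relation with $\widehat W$ and using the Cauchy--Schwarz inequality, we get
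\begin{equation}\label{eq:subelliptic}
\iint|\tau||\widehat W|^2\,dz\,d\tau\leq\|X_\xi W\|_2^2+\|X_{I\xi}W\|_2^2.
\end{equation}
Differentiation under the integral sign gives
\[
d\kappa(\xi,\zeta)=2\int\omega(X_\xi W,X_\zeta W)\,dt+\omega(\xi,\zeta)\int\omega(W,TW)\,dt.
\]
The last integral is at most $\int|\tau||\widehat W|^2\,d\tau$ in absolute value, which proves the first claim.

For the second, let $r=|z|$, so that $I\nabla u=ru'(r)\,r^{-2}Iz$. We have $X_{Iz}=\Theta+\frac12r^2T$, where $\Theta$ generates the rotations $z\mapsto\exp(\vartheta I)z$. Expand $\widehat W=\sum_{k\in\Z}\widehat W_k$ with $\Theta\widehat W_k=\sqrt{-1}\,k\widehat W_k$. These components are orthogonal with respect to every radial weight. Therefore
\[
\Bigl|\int\kappa(I\nabla u)\,dz\Bigr|\leq\sup|ru'|\,\sum_k\iint r^{-2}\bigl|k+\tfrac12r^2\tau\bigr|\,|\widehat W_k|^2\,dz\,d\tau.
\]
For $k\in\Z$ and $a\in\R$ we have $|k+a|\leq2|k+a|^2+|a|$, since $|k+a|<1/2$ implies $|k+a|=\dist(a,\Z)\leq|a|$. The sum is thus at most $2\|r^{-1}X_{Iz}W\|_2^2+\frac12\iint|\tau||\widehat W|^2$. As $r^{-1}|X_{Iz}W|\leq|DW|$, the claim follows from \eqref{eq:subelliptic}.
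\end{proof}

The second lemma makes precise the obstruction described in the overview. It is in the spirit of the wave cone conditions of compensated compactness \cite{Tar}.

\begin{lemm}\label{lem:fourier}
Let $m$ be a linear functional on matrices such that $m(I\Pi)=0$ for some positive definite symmetric matrix $\Pi$. Let $v\colon\R^{2n}\to\R^{2n}$ satisfy $\nabla v\in L^2$, and let $\beta$ be the $1$-form $\omega(v,dz)$. Suppose that $d\beta$, $\dive v$ and $m(\nabla v)$ are integrable and that $\int\dive v=0$. Then $\int m(\nabla v)=0$.
\end{lemm}

\begin{proof}
Consider the quadratic form $\mathfrak q(\xi)=m(I\xi\otimes\xi)$. Writing $\Pi=\sum\xi_k\otimes\xi_k$ for a basis $(\xi_k)$, we have $\sum\mathfrak q(\xi_k)=0$. So $\mathfrak q$ vanishes identically or takes both signs.

The Fourier transform of $\nabla v$ has the form $a(\xi)\otimes\sigma$, where $\sigma=\xi/|\xi|$ and $a\in L^2(\R^{2n};\mathbb C^{2n})$. The transform $\sigma\wedge Ia$ of $d\beta$ agrees a.e.\ with a continuous function, whose value at $0$ is the constant $2$-form $\beta_0=\int d\beta$. Its wedge product with $\sigma$ is zero, so $\sigma\wedge\beta_0=0$ for all $\sigma$. If $n\geq2$, this forces $\beta_0=0$. If $n=1$, the only coefficient of $d\beta$ is $\dive v$, and again $\beta_0=0$.

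It follows that $a=bI\sigma+o(1)$ as $\xi\to0$ outside a null set, with a scalar function $b\in L^2$. Taking the Fourier transform of $m(\nabla v)$, we find that $b(\xi)\mathfrak q(\sigma)\to\int m(\nabla v)$. If the limit were not zero, then $\mathfrak q$ would take both signs and $1/\mathfrak q(\sigma)$ would be square integrable near the origin. This is impossible, because an indefinite quadratic form vanishes on a cone that contains a smooth hypersurface.
\end{proof}

\subsection{A single column of beads}

In this subsection the beads are only those centered on $\{0\}\times100\Z$. Fix a smooth function $0\leq\chi\leq1$ on $\R^{2n}$ that is supported in $\{|z|<1\}$ and equals $1$ on $\{|z|\leq1/2\}$. Fix also $\Psi\in C_c^\infty(-1,1)$ with $\sum_{k\in\Z}\Psi(t-k)^2=1$. Put
\[
\psi_R(t)=\Psi(t/R^2)^2,\qquad\varphi_R(z,t)=\chi(z/R)\psi_R(t),\qquad \Omega_R=B(0,10\Lambda^2R).
\]
Thus $\int\psi_R\,dt=R^2$, and $\varphi_R$ is supported in $B(0,3R)$. We consider embeddings $f$ of $\Omega_R$ that are of class $\cQ(\lambda)$ off the beads, with $e$ and $\nu$ as in Section \ref{sec:defect}.

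\begin{lemm}\label{lem:column}
For every $M\geq1$ there is $C_M$ with the following property. Let $s\geq10$ and $0<\eta\leq1$, and let $R$ be sufficiently large, depending on $M,s,\eta$. If
\begin{equation}\label{eq:hyp}
e(\Omega_R)\leq MR^2\qquad\text{and}\qquad e(\Omega_R\cap\{|z|>s\})\leq\eta R^2,
\end{equation}
then $\nu(\varphi_R)\geq-C_M\sqrt\eta\,R^2$.
\end{lemm}

\begin{proof}
Fix $M,s,\eta$, and consider a sequence of data $(R,\lambda,\ell,f)$ satisfying \eqref{eq:hyp}, with $R\to\infty$. It suffices to prove the inequality along a subsequence. We suppress the index, and $o(\cdot)$ refers to this sequence. Constants may depend on $M$, but not on $s$ or $\eta$.

Let $A_0$ be as in Lemma \ref{lem:convex}. We may assume that $\ell$ and $A_0$ converge. Compose $f$ with the inverse of the volume-preserving automorphism $(z,t)\mapsto(A_0z,\rho(A_0)t)$. We denote the new map by $f=(F,h)$, and keep the meaning of $G$, $e$, $\nu$ and $\mu=\mu_f$. The estimates \eqref{eq:round} and \eqref{eq:bead} remain valid. Write
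\[
f(x)=x\,(w(x),p(x)),\quad\text{that is,}\quad w=F-z,\quad p=h-t-\tfrac12\omega(z,w).
\]
With $g_0=\Gamma(A_0)\geq0$ we have, as distributions,
\begin{equation}\label{eq:G}
G=g_0+\tfrac1Q(\mu-dx)-\ell(A_0Dw).
\end{equation}
Off the beads, Lemma \ref{lem:convex} and \eqref{eq:contact} become
\begin{gather}
(g_0+|Dw|^2+|Dw|^Q)\,dx\leq Ce,\label{eq:coercive}\\
X_\xi p=\omega(w,\xi)+\tfrac12\omega(w,X_\xi w).\label{eq:p}
\end{gather}

Only the beads centered in $B(0,6\Lambda^2R)$ will matter. There are $O(R^2)$ of them, so $\sum(1+e_y)\leq CR^2$ and $\max d_y=o(R)$. Let $V$ be the union of the corresponding balls $B(y,2)$. Then $|V|\leq CR^2$. For a continuous function $a$, set
\[
a^\flat=a+\sum_y\theta_y\,(a(y)-a).
\]
This function is constant near each bead and equals $a$ off $V$. By \eqref{eq:bead} and \eqref{eq:coercive},
\begin{equation}\label{eq:flat}
|w-w^\flat|\leq Cd_y\ \text{ on }B(y,2),\qquad\int_{B(0,5\Lambda^2R)}|Dw^\flat|^2\leq CR^2.
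\end{equation}

\smallskip
\emph{Step 1: the size of $w$ and $p$.} Translate so that $f(0)=0$. The maps $\delta_{1/R}\circ f\circ\delta_R$ on $B(0,5\Lambda^2)$ have images of bounded volume, by \eqref{eq:bead} and \eqref{eq:coercive}. By \eqref{eq:round} and Lemma \ref{lem:compact}, a subsequence converges locally uniformly. Since $R^2=o(R^Q)$, \eqref{eq:flat} shows that the first component of the limit is $z$. The limit is therefore quasiconformal, and by \eqref{eq:contact} it is the identity. Thus
\begin{equation}\label{eq:sup}
|w|=o(R),\qquad|p|=o(R^2)\qquad\text{uniformly on }B(0,4\Lambda^2R).
\end{equation}
These bounds persist under left translations of the target by elements of norm $o(R)$. We may thus arrange that $w^\flat$ has mean zero on $B(0,3\Lambda R)$, and then, by a vertical translation, that $p^\flat$ has mean zero on $B(0,3R)$.

Apply Theorem \ref{thm:facts}(ii) to $w^\flat$, and use H\"older's inequality separately on $\{|z|>s\}$ and on $\{|z|\leq s\}$. On the first set $\int|Dw^\flat|^2\leq C\eta R^2$. The second occupies a proportion $o(1)$ of the ball, and $q<2$. For large $R$ we obtain
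\begin{equation}\label{eq:wL2}
\|w^\flat\|_{L^2(B(0,3\Lambda R))}\leq C\sqrt\eta\,R^2.
\end{equation}
For $x\in B(y,2)$ we have $(w,p)(x)=(x^{-1}y)\,(w,p)(y)\,(f(y)^{-1}f(x))$. Hence $|p(x)-p(y)|\leq Cd_y(d_y+|w(y)|)$, which is $d_y\,o(R)$ if $y\in B(0,4\Lambda^2R)$. Off the beads, $|Dp|\leq|w|(1+|Dw|)$ by \eqref{eq:p}. Together with \eqref{eq:sup} and \eqref{eq:wL2}, these inequalities give
\begin{equation}\label{eq:Dp}
\|Dp^\flat\|_{L^2(V\cap B(0,3\Lambda R))}=o(R^2),\qquad\|Dp^\flat\|_{L^2(B(0,3\Lambda R))}\leq C\sqrt\eta\,R^2.
\end{equation}
So $\|p^\flat\|_{L^2(B(0,3R))}\leq C\sqrt\eta\,R^3$, by Theorem \ref{thm:facts}(ii). Let $\Delta=|w|/R+|p|/R^2$. Using \eqref{eq:sup} on $V$, we conclude that
\begin{equation}\label{eq:Delta}
\sup_{B(0,3R)}\Delta=o(1),\qquad\|\Delta\|_{L^2(B(0,3R))}\leq C\sqrt\eta\,R.
\end{equation}

\smallskip
\emph{Step 2: the volume.} Define the signed measure
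\[
Y=\mu-dx-\bigl(1+\tfrac1n\bigr)\tr Dw^\flat\,dx.
\]
The relation $DF\in\cC$ implies $\rho(DF)=1+\frac1n\tr Dw+O(|Dw|^2)$. Hence, by \eqref{eq:coercive},
\begin{equation}\label{eq:Y}
|Y|\leq Ce\quad\text{on }B(0,3R)\setminus V.
\end{equation}
We claim that $|Y(\varphi_R)|\leq C\sqrt\eta\,R^2$. In this step we write $\varphi=\varphi_R$, integrals and norms are taken over $B(0,3R)$, and $\approx$ means equality up to an error of at most $C\sqrt\eta\,R^2$.

By (T3), the set $f(B(0,3R))$ contains the support of $\varphi$ for large $R$. Therefore $\int\varphi\circ f\,d\mu=\int\varphi\,dx$. Taylor's formula gives
\[
\varphi\circ f=\varphi+X_w\varphi+pT\varphi+O(\Delta^2),\qquad |X_w\varphi|+|pT\varphi|\leq C\Delta.
\]
By \eqref{eq:bead} and \eqref{eq:coercive}, the measure $|\mu-dx|$ is at most $C|Dw^\flat|\,dx$ plus a measure of mass $CR^2$. Thus \eqref{eq:flat} and \eqref{eq:Delta} give $\int\Delta\,d|\mu-dx|\approx0$ and $\int\Delta^2\,dx\approx0$. It follows that
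\[
\mu(\varphi)-\int\varphi\approx-\int(X_w\varphi+pT\varphi)\approx-\int(X_{w^\flat}\varphi+p^\flat T\varphi),
\]
since the last two integrands agree off $V$ and are $o(1)$ on $V$. For an orthonormal basis $(\xi_k)$ of $\R^{2n}$ we have $\sum X_{\xi_k}X_{I\xi_k}=nT$. Hence
\[
-\int p^\flat T\varphi=\frac1n\sum_k\int X_{\xi_k}p^\flat\,X_{I\xi_k}\varphi\approx\frac1n\sum_k\int\omega(w^\flat,\xi_k)X_{I\xi_k}\varphi=-\frac1n\int X_{w^\flat}\varphi.
\]
In the middle step, the error off $V$ is at most $CR^{-1}\|w^\flat\|_2\|Dw^\flat\|_2$ by \eqref{eq:p}, and the error on $V$ is $o(R^2)$ by \eqref{eq:sup} and \eqref{eq:Dp}. Finally, $-\int X_{w^\flat}\varphi=\int\varphi\tr Dw^\flat$. This proves the claim.

\smallskip
\emph{Step 3: vertical averages.} Put $m(A)=\ell(A_0A)-\frac1{2n}\tr A$. Then \eqref{eq:G} reads
\begin{equation}\label{eq:G2}
G=g_0+\tfrac1QY-m(Dw^\flat)-\ell\bigl(A_0D(w-w^\flat)\bigr).
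\end{equation}
Since $A_0IA_0^{\mathsf T}=\rho(A_0)I$, we have $m(IA_0^{\mathsf T}A_0)=\rho(A_0)\ell(IA_0)=0$. The limit $m_\infty$ of the functionals $m$ therefore satisfies the hypothesis of Lemma \ref{lem:fourier}.

For a function $a(z,t)$ and $|z|<R$, let $\langle a\rangle(z)=R^{-2}\int a\psi_R\,dt$. Integration by parts in $t$ shows that
\[
\bigl|\partial_\xi\langle a\rangle-\langle X_\xi a\rangle\bigr|\leq C|\xi||z|R^{-2}\sup_{B(0,3R)}|a|.
\]
For $a=w^\flat$ and $a=p^\flat$, this tends to zero locally uniformly in $z$, by \eqref{eq:sup}. By \eqref{eq:flat} and Jensen's inequality, $\langle Dw^\flat\rangle$ is bounded in $L^2(\{|z|<R\})$. After subtracting constants and passing to a subsequence, the functions $\langle w^\flat\rangle$ thus converge weakly in $W^{1,2}_{\mathrm{loc}}(\R^{2n})$ to a map $v$ with $\nabla v\in L^2(\R^{2n})$, and $\langle Dw^\flat\rangle\to\nabla v$ weakly in $L^2_{\mathrm{loc}}$. We verify the remaining hypotheses of Lemma \ref{lem:fourier}. Integrability needs to be checked only on $\{|z|>2\}$.

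Off $V$ we have $G=e$, so $|m(Dw^\flat)|\,dx\leq Ce$ there by \eqref{eq:G2}, \eqref{eq:coercive} and \eqref{eq:Y}. Hence $m(\langle Dw^\flat\rangle)$ is bounded in $L^1(\{2<|z|<R\})$, and $m_\infty(\nabla v)\in L^1$.

Let $W=R^{-1}\chi(z/R)\Psi(t/R^2)w^\flat$. Then $\|DW\|_2\leq C$ by \eqref{eq:flat} and \eqref{eq:wL2}. Let $\kappa$ be the form in Lemma \ref{lem:bilinear}. As $\omega$ is alternating, $\kappa(\xi)=\langle\omega(w^\flat,X_\xi w^\flat)\rangle$ for $|z|<R/2$. Averaging \eqref{eq:p}, we obtain
\begin{equation}\label{eq:averaged}
d\langle p^\flat\rangle=\omega(\langle w^\flat\rangle,dz)+\tfrac12\kappa+o(1)
\end{equation}
uniformly on bounded subsets of $\{|z|>2\}$. Take the exterior derivative and pass to the limit. By Lemma \ref{lem:bilinear}, the form $d\beta$, where $\beta=\omega(v,dz)$, has finite total variation on $\{|z|>2\}$. So $d\beta\in L^1$, and also $\dive v=\frac12\sum_kd\beta(\xi_k,I\xi_k)\in L^1$.

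Next let $u\in C_c^\infty(\R^{2n})$ be radial, with $0\leq u\leq1$ and $u=1$ on $\{|z|\leq s\}$. Evaluate \eqref{eq:averaged} on the divergence-free field $I\nabla u$ and integrate. The left side and the subtracted constants contribute nothing, and $\omega(v,I\nabla u)=v\cdot\nabla u$. Lemma \ref{lem:bilinear} gives
\[
\Bigl|\int u\dive v\Bigr|\leq C\sup_z|z||\nabla u(z)|.
\]
Logarithmic cutoff functions $u$ tend to $1$ pointwise while the right side tends to $0$. Hence $\int\dive v=0$. Lemma \ref{lem:fourier} now shows that $\int m_\infty(\nabla v)=0$.

\smallskip
\emph{Step 4: conclusion.} Fix $u$ as above with $|\int u\,m_\infty(\nabla v)|\leq\sqrt\eta$. For large $R$, the function $\varphi_R-u\psi_R$ takes values in $[0,1]$ and vanishes on $\{|z|\leq s\}$. Therefore $\nu(\varphi_R)\geq\nu(u\psi_R)$. Also $|Y(u\psi_R)|\leq C\sqrt\eta\,R^2$, by Step 2, \eqref{eq:Y} and \eqref{eq:hyp}. On each $B(y,2)$ the function $u\psi_R$ has Lipschitz constant at most $CR^{-2}$. Consequently $\nu(u\psi_R)=G(u\psi_R)+O(1)$ by \eqref{eq:Gnu}, and the last term of \eqref{eq:G2} contributes $O(1)$ to $G(u\psi_R)$ by \eqref{eq:flat}. Since $g_0\geq0$, we obtain
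\[
R^{-2}\nu(\varphi_R)\geq-C\sqrt\eta-\int u\,m(\langle Dw^\flat\rangle)\,dz-o(1).
\]
The integral converges to $\int u\,m_\infty(\nabla v)$, and the lemma follows.
\end{proof}

We now remove the assumptions \eqref{eq:hyp}.

\begin{lemm}\label{lem:column2}
For every $\varepsilon\in(0,1)$ there is $C_\varepsilon$ such that, for each $s\geq10$ and all sufficiently large $R$, depending on $\varepsilon$ and $s$,
\[
\nu(\varphi_R)\geq-\varepsilon R^2-\varepsilon\,e(\Omega_R)-C_\varepsilon\,e(\Omega_R\cap\{|z|>s\}).
\]
\end{lemm}

\begin{proof}
By \eqref{eq:b} and Young's inequality, $\nu(\varphi_R)\geq-C_1R^2-\frac\varepsilon2e(\Omega_R)$ with $C_1=C_1(\varepsilon)\geq1$. Let $M=2C_1/\varepsilon$, choose $\eta\in(0,1]$ with $C_M\sqrt\eta\leq\varepsilon$, and put $C_\varepsilon=C_1/\eta$. If either condition in \eqref{eq:hyp} fails, this estimate suffices. Otherwise Lemma \ref{lem:column} applies.
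\end{proof}

\subsection{Proof of Proposition \ref{prop:perforated}}

It is enough to prove the proposition for $\varepsilon<1$ and with $C\varepsilon$ in place of $\varepsilon$ in part (b). Fix an integer $L\geq C_\varepsilon/\varepsilon$. Put $s_1=10$. For $i=1,\dots,L$, choose $R_i\in10\N$ so large that $R_i\geq s_i$ and Lemma \ref{lem:column2} holds with $(s,R)=(s_i,R_i)$, and put $s_{i+1}=10\Lambda^2R_i$. Finally, let $S=2s_{L+1}+100$.

By \eqref{eq:round} and Lemma \ref{lem:compact}, a subsequence of $(f_j)$ converges to a constant or to a quasiconformal embedding $f$. This proves (a). Assume that $f$ is an embedding. Let $\ell$ satisfy \eqref{eq:ell}, and let $\varphi\in C_c^\infty(\Omega)$ be nonnegative. We claim that
\begin{equation}\label{eq:goal}
G_f(\varphi)\geq-\gamma\int\varphi,\qquad\gamma=C\varepsilon S^{-2n}.
\end{equation}

Write $r=r_j$. Let $G,e,\nu$ refer to the map $\delta_{1/r}\circ f_j\circ\delta_r$, which is of class $\cQ(\lambda)$ off $P$, and let $\Phi=\varphi\circ\delta_r$. Then $G(\Phi)=r^{-Q}G_{f_j}(\varphi)$. The Lipschitz constant of $\Phi$ is $O(r)$. In any neighborhood of fixed width of its support, $|\nu|$ and $\sum(1+e_y)$ are $O(r^{-Q})$, because the $f_j$ are uniformly bounded. In the sums and integrals below we may therefore replace a value of $\Phi$ by its value at a point a bounded distance away, at a total cost $o(r^{-Q})$. For the same reason, \eqref{eq:Gnu} gives $G(\Phi)=\nu(\Phi)+o(r^{-Q})$.

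By \eqref{eq:b} we have $b_y\geq-C-\frac12e_y$. Since $\Sigma$ has density $S^{-2n}/100$, it follows that
\begin{equation}\label{eq:crude}
\nu(\Phi)\geq\tfrac12e(\Phi)-CS^{-2n}\int\Phi-o(r^{-Q}).
\end{equation}

Fix $i$ and write $R=R_i$. For $x=(z_0,kR^2)$ with $z_0\in S\Z^{2n}$ and $k\in\Z$, left translation by $x$ carries the column of beads over $0$ onto the column over $z_0$. No other column meets $x\Omega_R$. Apply Lemma \ref{lem:column2} on $x\Omega_R$, multiply by $\Phi(x)$, and sum over all such $x$ in the support of $\Phi$. The balls $x\Omega_R$ have overlap bounded in terms of $n$, and the points $x$ have density $S^{-2n}R^{-2}$. The translates of $\varphi_R$ add up to $\sum_{z_0}\chi((z-z_0)/R)$. This function is at most $1$, and it equals $1$ on $\Sigma$, outside of which $\nu$ is nonnegative. We obtain
\[
\nu(\Phi)\geq-\varepsilon S^{-2n}\int\Phi-C\varepsilon\,e(\Phi)-CC_\varepsilon\int_{Z_i}\Phi\,de-o(r^{-Q}),
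\]
where $Z_i=\{(z,t):s_i<\dist(z,S\Z^{2n})<s_{i+1}\}$. The sets $Z_i$ are disjoint. Averaging over $i$ and using $L\geq C_\varepsilon/\varepsilon$, we get
\[
\nu(\Phi)\geq-\varepsilon S^{-2n}\int\Phi-C\varepsilon\,e(\Phi)-o(r^{-Q}).
\]
Eliminating $e(\Phi)$ by means of \eqref{eq:crude} gives $\nu(\Phi)\geq-C\varepsilon S^{-2n}\int\Phi-o(r^{-Q})$. Since $G_{f_j}(\varphi)\to G_f(\varphi)$, this proves \eqref{eq:goal}.

Thus $\Gamma(DF)\geq-\gamma$ a.e. The same argument applies to the maps $\delta_a\circ f_j$, for each $a>0$. Letting $a$ and $\ell$ run through countable dense sets, we find that at almost every point
\[
\frac{aN(DF)}\lambda\leq\frac{a^QJ(DF)}Q+1-\frac1Q+\gamma\qquad\text{for all }a>0.
\]
Take $a=J(DF)^{-1/Q}$, or let $a\to\infty$ if $J(DF)=0$. The result is $N(DF)\leq\lambda(1+\gamma)J(DF)^{1/Q}$, which is (b). In the situation of (c) we have $G_{f_j}\geq0$, so \eqref{eq:goal} holds with $\gamma=0$. This completes the proof of Proposition \ref{prop:perforated}.\qed

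\section{Perforation and iteration scheme}\label{sec:scheme}

Call a sequence $(E_j)$ of closed subsets of $\Hn$ \emph{$\lambda$-negligible} if the following holds for every domain $\Omega$. Whenever $f_j\colon\Omega\to\Hn$, defined for infinitely many $j$, are uniformly bounded embeddings of class $\cQ(1)$ on $\Omega\setminus E_j$, a subsequence converges locally uniformly to a constant or to an embedding of class $\cQ(\lambda)$. We say that the sequence has \emph{codensity} $\sigma$ if the indicator functions of $\Hn\setminus E_j$ converge weak-$*$ in $L^\infty$ to the constant $\sigma$.

\begin{prop}\label{prop:scheme}
For every $\varepsilon>0$ there is a $(1+\varepsilon)$-negligible sequence of codensity less than $\varepsilon$.
\end{prop}

Negligibility can be checked locally: it is enough to consider $\Omega=4B$, where $B$ is a rational ball, and to obtain the conclusion on $B$. Indeed, for a general domain a diagonal argument then gives a locally uniform limit. By connectedness, this limit is either constant or is near each point an embedding of class $\cQ(\lambda)$. In the second case it is injective by (T2).

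\begin{lemm}\label{lem:step}
Let $\varepsilon$ and $S$ be as in Proposition \ref{prop:perforated}, and put $c_n=|B(0,1/2)|/100$. Suppose that there is a $\lambda$-negligible sequence of codensity $\sigma$, where $1\leq\lambda\leq2$. Then there is a $\lambda(1+\varepsilon S^{-2n})$-negligible sequence of codensity $\sigma(1-c_nS^{-2n})$.
\end{lemm}

\begin{proof}
Let $(E_j)$ be the given sequence. Put $P_k=\delta_{1/k}P$, and let $P_k'$ be the union of the closed balls concentric with the beads of $P_k$ and of half their radius. The new sequence will be $E_{j(k)}\cup P_k'$, for rapidly increasing $j(k)$.

Fix a rational ball $B$, a number $M\in\N$, and $k$ so large that the radius of $B$ exceeds $10/k$. We claim that the following holds for all large $j$.
\begin{enumerate}
\item[($*$)] If $f\colon4B\to B(0,M)$ is an embedding of class $\cQ(1)$ off $E_j\cup P_k'$, then there is a map $\widehat f\colon2B\to\br B(0,M)$ with $d(f,\widehat f)\leq1/k$ on $2B\setminus\inter P_k$ that is constant or is an embedding of class $\cQ(\lambda)$ off $P_k$.
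\end{enumerate}
Suppose that there are counterexamples $f_j$ for infinitely many $j$. Since paths can be rerouted around the beads, $3B\setminus P_k'$ lies in a single component $\Omega$ of $4B\setminus P_k'$. By negligibility, a subsequence converges locally uniformly on $\Omega$ to a map $f_\infty$. The convergence is uniform on $2B\setminus\inter P_k$. If $f_\infty$ is constant, we have a contradiction. So $f_\infty$ is an embedding of class $\cQ(\lambda)$.

Let $B'$ be a bead of $P_k$ that meets $2B$. The sphere $f_\infty(\partial B')$ is bicollared. By the generalized Schoenflies theorem \cite{Bro}, the closure of its bounded complementary component is a topological ball, so $f_\infty|_{\partial B'}$ extends to a homeomorphism of $B'$ onto that ball. If $x\in\Omega\setminus B'$, the winding number of $f_j|_{\partial B'}$ about $f_j(x)$ is zero. The same then holds for $f_\infty$, so $f_\infty(x)$ lies outside the ball. In particular, the balls belonging to different beads are disjoint. Using these extensions on the beads and $f_\infty$ elsewhere, we obtain an embedding $\widehat f\colon2B\to\br B(0,M)$. It satisfies ($*$) for all late members of the subsequence. This contradiction proves the claim.

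Enumerate the pairs $(B,M)$. Choose $j(k)$ so that ($*$) holds for those of the first $k$ pairs in which the radius of $B$ exceeds $10/k$. The sequence $(P_k')$ has codensity $1-c_nS^{-2n}$, and the weak-$*$ topology is metrizable on bounded sets. By taking $j(k)$ large we can therefore also ensure that $(E_{j(k)}\cup P_k')$ has codensity $\sigma(1-c_nS^{-2n})$.

Now let $f_k\colon4B\to B(0,M)$ be embeddings of class $\cQ(1)$ off $E_{j(k)}\cup P_k'$, for infinitely many $k$, and let $\widehat f_k$ be given by ($*$). A subsequence of $(\widehat f_k)$ converges locally uniformly on $2B$ to a map $f$ that is constant or an embedding of class $\cQ(\lambda(1+\varepsilon S^{-2n}))$. This is clear if infinitely many $\widehat f_k$ are constant, and otherwise it is Proposition \ref{prop:perforated}. Along this subsequence, $d(f_k,f)\to0$ uniformly on $\frac32B\setminus\inter P_k$. That set contains the boundary of every bead meeting $B$. By (T1) and the continuity of $f$, we conclude that $f_k\to f$ uniformly on $B$.
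\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:scheme}]
By Proposition \ref{prop:perforated}(c), the sequence of empty sets is $1$-negligible. Its codensity is $1$. Let $\varepsilon_1>0$ be small, and take the corresponding $S$. Apply Lemma \ref{lem:step} repeatedly, $\lceil\varepsilon_1^{-1/2}S^{2n}\rceil$ times. Throughout the process $\lambda\leq\exp(2\varepsilon_1^{1/2})\leq2$, and the final codensity is at most $\exp(-c_n\varepsilon_1^{-1/2})$. These bounds tend to $1$ and $0$, respectively, as $\varepsilon_1\to0$.
\end{proof}

\section{Removability}\label{sec:removability}

We now prove Theorem \ref{thm:main1}. Enumerate all triples $(N,B,M)$, where $N$ is a norm as in \eqref{eq:N} with rational $\alpha_1,\alpha_2$, $B$ is a rational ball, and $M\in\N$. We write $\cQ_N(\lambda)$ to indicate the norm. For the $i$-th triple there is a closed set $E^i$ with the following properties:
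\begin{enumerate}[\upshape(i)]
\item $|2B\setminus E^i|<2^{-i}\varepsilon$;
\item every embedding $2B\to B(0,M)$ of class $\cQ_N(1)$ off $E^i$ is, on $B$, within distance $1/M$ of a constant or of an embedding of class $\cQ_N(1+1/M)$.
\end{enumerate}
Indeed, Proposition \ref{prop:scheme} provides a $(1+1/M)$-negligible sequence of codensity less than $2^{-i}\varepsilon/|2B|$. All sufficiently late members satisfy (i). They also satisfy (ii), since otherwise a sequence of counterexamples would contradict negligibility. Let $U$ be the union of the open sets $2B\setminus E^i$ over all triples. Then $|U|<\varepsilon$.

Let $f\colon\Omega\to\Hn$ be an embedding that is $K$-quasiconformal on $\Omega\cap U$. Choose positive rationals $\alpha_1,\alpha_2$ with $\alpha_1+2n\alpha_2\leq K^{-2/Q}$, and let $N$ be the corresponding norm. Then $N(A)^Q\leq\|A\|^Q/K$, so $f$ is of class $\cQ_N(1)$ on $\Omega\cap U$. Let $B$ be a rational ball with $\br{2B}\subset\Omega$. For all large $M$, property (ii) of the triple $(N,B,M)$ applies to $f$. Since $f$ is injective, the approximating map is not constant when $M$ is large. Thus $f|_B$ is a uniform limit of embeddings of class $\cQ_N(1+1/M)$, with $M\to\infty$. By Proposition \ref{prop:perforated}(c), $f|_B$ is of class $\cQ_N(\lambda)$ for every $\lambda>1$, and hence of class $\cQ_N(1)$.

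Such balls $B$ cover $\Omega$. So $f$ is locally quasiconformal on $\Omega$, and
\[
\alpha_1^{Q/2}\|DF\|^Q\leq N(DF)^Q\leq J(DF)\quad\text{a.e.}
\]
Letting $\alpha_1\to K^{-2/Q}$ shows that $f$ is $K$-quasiconformal. This proves Theorem \ref{thm:main1}. Corollary \ref{cor:dilatation} follows by taking $K=\esssup_{\Omega\cap U}K_f$. Here $\Omega\cap U$ is nonempty, because every ball admits an embedding that is not quasiconformal.\qed

\subsection{Proof of Theorem \ref{thm:main2}}

We may assume that $\varepsilon<|Z|$. Take $U$ as in Theorem \ref{thm:main1} with $|U|<\varepsilon/2$, and let $Z'$ be the set of points of $Z\setminus U$ with no rational coordinate. By inner regularity, $Z'$ contains a compact set $E$ with $|Z\setminus E|<\varepsilon$. This set is totally disconnected. After discarding countably many points we may assume that it is perfect, so it is a Cantor set. A homeomorphism that is quasiconformal off $E$ is $K$-quasiconformal on $U$ for some $K$. By Theorem \ref{thm:main1}, it is $K$-quasiconformal everywhere.\qed

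\end{document}
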